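# The Katowice problem: $\omega^*$ and $\omega_1^*$ are not homeomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the Boolean algebras $\mathcal P(\omega)/\mathrm{fin}$ and $\mathcal P(\omega_1)/\mathrm{fin}$ are not isomorphic. This solves the Katowice problem. We then show that the Čech–Stone remainder of a non-compact locally compact metrizable space determines the weight of the space. Finally, two such spaces have homeomorphic remainders if and only if their posets of one-point metrizable extensions are isomorphic. This answers a question of Koushesh.

## 1. Introduction

Write $X^*=\beta X\setminus X$, and give cardinals the discrete topology. The *Katowice problem*, posed by M. Turzański, asks whether $\lambda^*$ and $\mu^*$ can be homeomorphic for distinct infinite cardinals $\lambda,\mu$. By Stone duality, it asks whether $\mathcal P(\lambda)/\mathrm{fin}$ and $\mathcal P(\mu)/\mathrm{fin}$ can be isomorphic.

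### Previous results

Frankiewicz [5] and Balcar and Frankiewicz [1] showed in 1977–78 that the only pair for which this could happen is $\{\omega,\omega_1\}$. That case has remained open; see [7, Question 36].

A homeomorphism between $\omega^*$ and $\omega_1^*$ was known to imply $2^{\aleph_0}=2^{\aleph_1}$, $\mathfrak d=\aleph_1$, and the existence of a strong $Q$-sequence. Chodounský [2] showed that these consequences are jointly consistent. Chodounský, Dow, Hart and de Vries [3] proved that a homeomorphism would also give a non-trivial autohomeomorphism of $\omega^*$. For the algebras $\mathcal P(\lambda)/[\lambda]^{<\kappa}$ with $\kappa$ regular, the Balcar–Frankiewicz argument likewise leaves only the pair $\{\kappa,\kappa^+\}$; see [11, Section 2].

The same obstacle occurs in the theory of one-point extensions. Let $\mathcal E(X)$ be the set of one-point metrizable extensions of $X$, up to equivalence. Put $Y_1\le Y_2$ if some continuous map $Y_2\to Y_1$ fixes $X$ pointwise. Henriksen, Janos and Woods [8] proved that, for *separable* non-compact locally compact metrizable spaces, $\mathcal E(X)\cong\mathcal E(Y)$ if and only if $X^*$ and $Y^*$ are homeomorphic.

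Koushesh [10] obtained non-separable analogues for certain subposets of $\mathcal E(X)$. He asked whether, in the non-separable case, $X^*$ or one of its subspaces determines and is determined by $\mathcal E(X)$ [10, Question 7.1]. The poset $\mathcal E(\omega)$ has a least element and $\mathcal E(\omega_1)$ does not. So removing separability from the theorem of [8] requires solving the Katowice problem.

### New results

All results are theorems of ZFC.

**Theorem A.** *The algebras $\mathcal P(\omega)/\mathrm{fin}$ and $\mathcal P(\omega_1)/\mathrm{fin}$ are not isomorphic. More generally, if $\kappa$ is an infinite regular cardinal and $\kappa\le\lambda<\mu$, then*
$$\mathcal P(\lambda)/[\lambda]^{<\kappa}\not\cong\mathcal P(\mu)/[\mu]^{<\kappa}.$$

In particular, every automorphism of $\mathcal P(\lambda)/\mathrm{fin}$ is cardinality-preserving. This is a hypothesis in several results of [11].

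**Theorem B.** *If $X$ and $Y$ are non-compact locally compact metrizable spaces with homeomorphic remainders, then $w(X)=w(Y)$.*

**Theorem C.** *For non-compact locally compact metrizable spaces $X$ and $Y$, the posets $\mathcal E(X)$ and $\mathcal E(Y)$ are isomorphic if and only if $X^*$ and $Y^*$ are homeomorphic.*

The proof of Theorem A has two parts. A diagonal argument shows that an isomorphism cannot be induced by point maps on uncountably many disjoint infinite subsets of $\omega_1$. An argument about increasing $\omega_1$-chains shows that every isomorphism is so induced.

Three ingredients are familiar. Lemma 2.1 is the observation behind the known proof that an isomorphism implies $\mathfrak d=\aleph_1$. The uniformization used in Lemma 2.3 is the known strong $Q$-sequence property. For both, see [3, Section 3]. The recursion in Lemma 2.2 is a simple case of the colouring argument in Katětov's three-set theorem [9].

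## 2. Proof of Theorem A

Write $=^*$ and $\subseteq^*$ for equality and inclusion modulo finite sets. Put
$$K=\omega_1\times\omega,\qquad H_\alpha=\{\alpha\}\times\omega\quad(\alpha<\omega_1).$$
Suppose that $\mathcal P(\omega)/\mathrm{fin}\cong\mathcal P(K)/\mathrm{fin}$. Choosing representatives gives a map $F:\mathcal P(\omega)\to\mathcal P(K)$ such that:

- $F$ preserves the Boolean operations modulo finite sets;
- $a\subseteq^* b$ if and only if $F(a)\subseteq^*F(b)$;
- every subset of $K$ is almost equal to some $F(a)$.

Fix infinite sets $a_\alpha\subseteq\omega$ with $F(a_\alpha)=^*H_\alpha$.

**Lemma 2.1.** *For every $f:K\to\omega$ there are pairwise disjoint sets $w_m\subseteq\omega\setminus(m+1)$, for $m<\omega$, with $F(w_m)=^*f^{-1}\{m\}$. Moreover, for every $Z\subseteq\omega$, the set*
$$F\Big(\bigcup_{m\in Z}w_m\Big)\,\triangle\, f^{-1}[Z]$$
*is countable.*

*Proof.* Choose $w'_m$ with $F(w'_m)=^*f^{-1}\{m\}$. These sets are pairwise almost disjoint. Hence
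$$w_m=w'_m\setminus\Big((m+1)\cup\bigcup_{j<m}w'_j\Big)$$
is almost equal to $w'_m$, and the $w_m$ are pairwise disjoint.

Let $w=\bigcup_{m\in Z}w_m$. If $m\in Z$, then $f^{-1}\{m\}\subseteq^*F(w)$. If $m\notin Z$, then $f^{-1}\{m\}\cap F(w)$ is finite. Thus $F(w)\triangle f^{-1}[Z]$ meets each of the countably many fibres of $f$ in a finite set. ∎

**Lemma 2.2.** *For every $f:K\to\omega$ there is $y\subseteq\omega$ such that, for all but countably many $x\in K$,*
$$x\in F(y)\iff f(x)\notin y. \tag{1}$$

*Proof.* Take the sets $w_m$ from Lemma 2.1. Define $y$ by recursion on $k$: put $k\in y$ if and only if $k\in w_m$ for some $m<k$ with $m\notin y$. Every element of $w_m$ exceeds $m$, so
$$y=\bigcup_{m\notin y}w_m.$$
Apply Lemma 2.1 with $Z=\omega\setminus y$. ∎

**Lemma 2.3.** *Let $\langle\mathcal R_\eta:\eta<\omega_1\rangle$ be an increasing sequence of families with union $\mathcal P(\omega)$. Suppose each $\mathcal R_\eta$ is closed under binary intersections and finite modifications. Then $\mathcal P(a_\delta)\subseteq\mathcal R_\eta$ for some $\delta,\eta<\omega_1$.*

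*Proof.* Suppose not. For each $\delta$, choose $\eta(\delta)\ge\delta$ with $a_\delta\in\mathcal R_{\eta(\delta)}$. Then choose $z_\delta\subseteq a_\delta$ with $z_\delta\notin\mathcal R_{\eta(\delta)}$. There is $z\subseteq\omega$ such that
$$F(z)=^*\bigcup_{\delta<\omega_1}\big(F(z_\delta)\cap H_\delta\big).$$
For every $\delta$ we have $F(z\cap a_\delta)=^*F(z_\delta)\cap H_\delta=^*F(z_\delta)$, and so $z\cap a_\delta=^*z_\delta$.

Choose $\delta$ with $z\in\mathcal R_\delta$. Both $z$ and $a_\delta$ belong to $\mathcal R_{\eta(\delta)}$. Hence so does $z_\delta$, a contradiction. ∎

### The contradiction

Apply Lemma 2.1 to the projection $(\alpha,n)\mapsto n$. Call the resulting sets $v_n$, and write $v(Z)=\bigcup_{n\in Z}v_n$. Define
$$\mathcal R_\eta=\big\{Z\subseteq\omega:\ F(v(Z)\cap a_\alpha)=^*\{\alpha\}\times Z\ \text{ for all }\alpha\in[\eta,\omega_1)\big\}.$$
These families increase with $\eta$. They satisfy the other hypotheses of Lemma 2.3:

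- They are closed under binary intersections, because $v(Z\cap Z')=v(Z)\cap v(Z')$.
- They are closed under finite modifications. Indeed, $F(v_n\cap a_\alpha)=^*\{(\alpha,n)\}$, so every $v_n\cap a_\alpha$ is finite.
- Their union is $\mathcal P(\omega)$. Indeed, $F(v(Z))\triangle(\omega_1\times Z)$ is countable, so it misses $H_\alpha$ for all sufficiently large $\alpha$.

Lemma 2.3 therefore gives an infinite $B\subseteq\omega$ and $\eta<\omega_1$ such that
$$F(v(Z)\cap a_\alpha)=^*\{\alpha\}\times Z\qquad\text{for all }Z\subseteq B\text{ and all }\alpha\ge\eta. \tag{2}$$

Define $f:K\to\omega$ by $f(\alpha,n)=\min(v_n\cap a_\alpha)$ if this set is non-empty, and $f(\alpha,n)=0$ otherwise.

**Claim.** *Let $y\subseteq\omega$ and $\alpha\ge\eta$. For all but finitely many $n\in B$,*
$$(\alpha,n)\in F(y)\iff f(\alpha,n)\in y. \tag{3}$$

*Proof.* Applying (2) to $Z_0=\{n\in B:v_n\cap a_\alpha=\emptyset\}$ shows that $Z_0$ is finite. Let $Z=\{n\in B:(\alpha,n)\in F(y)\}$. Applying (2) to $B$ and to $Z$ gives
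$$F(y\cap v(B)\cap a_\alpha)=^*F(y)\cap(\{\alpha\}\times B)=\{\alpha\}\times Z=^*F(v(Z)\cap a_\alpha).$$
Consequently
$$y\cap v(B)\cap a_\alpha=^*v(Z)\cap a_\alpha.$$
The points $f(\alpha,n)$, for $n\in B\setminus Z_0$, are distinct elements of $v(B)\cap a_\alpha$. Such a point lies in $v(Z)$ exactly when $n\in Z$. This proves the claim. ∎

Now take the set $y$ given by Lemma 2.2 for this $f$. Choose $\alpha\ge\eta$ such that (1) holds at every point of $H_\alpha$. Since $B$ is infinite, (3) holds for some $n\in B$. This contradicts (1) at $(\alpha,n)$. Hence
$$\mathcal P(\omega)/\mathrm{fin}\not\cong\mathcal P(\omega_1)/\mathrm{fin}.$$

### The general statement

Let $\kappa$ be regular, and write $Q(S)=\mathcal P(S)/[S]^{<\kappa}$. In the proof above, replace $\omega,\omega_1$ by $\kappa,\kappa^+$. Replace "finite", "infinite" and "countable" by "of size $<\kappa$", "of size $\ge\kappa$" and "of size $\le\kappa$". Besides recursion on $\kappa$, the proof then uses only these facts:

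- a union of fewer than $\kappa$ sets of size $<\kappa$ has size $<\kappa$;
- a union of $\kappa$ such sets has size at most $\kappa$;
- subsets of $\kappa^+$ of size at most $\kappa$ are bounded.

Thus $Q(\kappa)\not\cong Q(\kappa^+)$. It follows that $Q(\kappa)\not\cong Q(\mu)$ for every $\mu>\kappa$: otherwise restrict the isomorphism below the class of $\kappa^+\subseteq\mu$.

The remaining reduction is classical [1, 5]. Let $\lambda\ge\kappa$ be least such that $Q(\lambda)\cong Q(\mu)$ for some $\mu>\lambda$. By minimality, the image of each initial segment $\alpha<\lambda$ has a representative $N_\alpha$ of size at most $\lambda$. The set $\mu\setminus\bigcup_{\alpha<\lambda}N_\alpha$ has size $\mu$. Let $A\subseteq\lambda$ represent its preimage. Then $|A|\ge\kappa$ and $|A\cap\alpha|<\kappa$ for every $\alpha<\lambda$, so $A$ has order type $\kappa$. This gives $Q(\kappa)\cong Q(\mu)$, a contradiction. Theorem A is proved. ∎

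## 3. Proof of Theorem B

From now on, $X$ and $Y$ are non-compact locally compact metrizable spaces. We use the following standard facts [4, 6].

We can write $X=\bigoplus_{i\in I}X_i$, where each $X_i$ is separable and non-compact. Then $w(X)=|I|+\aleph_0$. Put $X_J=\bigcup_{i\in J}X_i$ for $J\subseteq I$. A closed subset of $X$ is separable if and only if it is $\sigma$-compact, if and only if it meets only countably many $X_i$.

For closed $A\subseteq X$, identify $A^*$ with $\operatorname{cl}_{\beta X}A\setminus X$. Then $(A\cap A')^*=A^*\cap A'^*$, and $A^*=\emptyset$ exactly when $A$ is compact.

For $g\in C_b(X)$, let $g^\beta$ be its extension to $\beta X$, and let $g^*=g^\beta|X^*$. Every continuous real function on $X^*$ has this form. We have $g^*=0$ exactly when $g$ vanishes at infinity, and in that case $\{g\ne0\}$ is $\sigma$-compact. Every clopen subset of $X^*$ is $A^*$ for some closed $A$: if its indicator is $g^*$, take $A=\{g\ge 1/2\}$.

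**Lemma 3.1.** *Let $0\le g\in C_b(X)$, and let $U=\{u\in X^*:g^*(u)>0\}$.*

*(a) If $g$ has no zero in $X$, then $U$ is $C^*$-embedded in $X^*$.*

*(b) If $U$ is $C^*$-embedded in $X^*$, then the boundary of $g^{-1}\{0\}$ in $X$ is separable.*

*Proof.* (a) The set $T=\{g^\beta>0\}$ is $\sigma$-compact, hence normal, and $U$ is closed in $T$. Since $X\subseteq T$, we have $\beta T=\beta X$. A bounded continuous function on $U$ therefore extends to $T$ and then to $\beta X$.

(b) Suppose the boundary is not separable. For uncountably many $i$, choose a zero $x_i\in X_i$ of $g$ and distinct points $x_{i,n}\in X_i$ with $x_{i,n}\to x_i$ and $g(x_{i,n})>0$. The points $x_{i,n}$ form a closed discrete subset of $G=\{g>0\}$. So there is a continuous $s:G\to[-1,1]$ with $s(x_{i,n})=(-1)^n$.

Let $t=gs$ on $G$ and $t=0$ elsewhere. Then $t$ is continuous and $|t|\le g$. By hypothesis, there is $r\in C_b(X)$ with $r^*=t^*/g^*$ on $U$. Hence $(rg-t)^*=0$, and $rg=t$ outside a $\sigma$-compact set. For some $i$ we get $r(x_{i,n})=(-1)^n$ for all $n$, contradicting continuity at $x_i$. ∎

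**Proposition 3.2.** *If $X$ is separable, then $X^*$ is not homeomorphic to $\omega_1^*$.*

*Proof.* Suppose it is. We reduce to zero-dimensional $X$ and adapt Section 2.

*Step 1: reduction.* The complement of some compact subset of $X$ contains no non-degenerate continuum. Otherwise there is a disjoint locally finite sequence of non-degenerate continua $C_n$. Choose distinct $x_n,x'_n\in C_n$. As $X^*$ is zero-dimensional, there is $r\in C_b(X)$ such that $r^*$ is $\{0,1\}$-valued, is $0$ on $\{x_n:n<\omega\}^*$, and is $1$ on $\{x'_n:n<\omega\}^*$. Then $r$ takes the value $1/2$ on all but finitely many $C_n$. So $r^*$ takes the value $1/2$, which is impossible.

Removing a relatively compact open set does not change the remainder. We may thus assume that $X=\bigoplus_{m<\omega}L_m$, where each $L_m$ is non-empty, compact and zero-dimensional.

Let $\operatorname{Clop}(X)$ be the algebra of clopen sets. For its members, let $a=^*b$ mean that $a\triangle b$ is compact. By Stone duality, there is a map $F:\operatorname{Clop}(X)\to\mathcal P(K)$ inducing an isomorphism from $\operatorname{Clop}(X)/{=^*}$ onto $\mathcal P(K)/\mathrm{fin}$. Fix clopen sets $a_\alpha$ with $F(a_\alpha)=^*H_\alpha$.

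*Step 2: partitions and diagonalization.* Let $f:K\to X$ be any function. As in Lemma 2.1, choose pairwise disjoint clopen sets $w_m\subseteq\bigcup_{n>m}L_n$ with $F(w_m)=^*f^{-1}[L_m]$.

Non-trivial countable Boolean algebras are projective, since every non-empty closed subset of the Cantor set is a retract. That is, a homomorphism from such an algebra into a quotient algebra lifts. Hence there are homomorphisms $\theta_m:\operatorname{Clop}(L_m)\to\operatorname{Clop}(w_m)$ with $F(\theta_m(c))=^*f^{-1}[c]$. For clopen $Z\subseteq X$, put
$$\theta_f(Z)=\bigcup_m\theta_m(Z\cap L_m).$$
This set is clopen, because the family of the $w_m$ is locally finite. The map $\theta_f$ preserves binary unions, intersections and differences. For compact open $c$ we have $F(\theta_f(c))=^*f^{-1}[c]$.

For every clopen $Z$, the set $F(\theta_f(Z))\triangle f^{-1}[Z]$ meets each $f^{-1}[L_m]$ in a finite set. Thus
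$$F(\theta_f(Z))\triangle f^{-1}[Z]\text{ is countable.} \tag{4}$$

The set $\theta_f(Z)\cap L_n$ depends only on $Z\cap\bigcup_{m<n}L_m$. By recursion on $n$, there is a clopen $y$ with $y=\theta_f(X\setminus y)$. By (4), this $y$ satisfies (1) for all but countably many $x\in K$.

*Step 3: the chain argument.* For each $\delta<\omega_1$, list the non-empty sets among the $a_\delta\cap L_m$, without repetition, as $\langle d_{\delta,n}:n<\omega\rangle$. Choose $e:\omega_1\to\omega_1$ taking every value uncountably often. Choose $\pi:K\to X$ with $\pi(\alpha,n)\in d_{e(\alpha),n}$. Define
$$\mathcal R_\eta=\big\{Z\in\operatorname{Clop}(X):F(\theta_\pi(Z)\cap a_\alpha)=^*\pi^{-1}[Z]\cap H_\alpha\text{ for all }\alpha\ge\eta\big\}.$$
These families increase and are closed under binary intersections. By (4), their union is $\operatorname{Clop}(X)$. If $c$ is compact open, then $\pi^{-1}[c]\cap H_\alpha$ is finite, so $\theta_\pi(c)\cap a_\alpha$ is compact. Hence each $\mathcal R_\eta$ is closed under $=^*$.

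The proof of Lemma 2.3 applies word for word to clopen sets. It gives $\delta,\eta$ such that $\mathcal R_\eta$ contains every clopen subset of $a_\delta$.

Let $E=\{\alpha\ge\eta:e(\alpha)=\delta\}$, an uncountable set. For $\alpha\in E$, put $c_{\alpha,n}=\theta_\pi(d_{\delta,n})\cap a_\alpha$. For fixed $\alpha$, these sets form a disjoint locally finite family. Taking $Z=\bigcup_{n\in S}d_{\delta,n}$ gives
$$F\Big(\bigcup_{n\in S}c_{\alpha,n}\Big)=^*\{\alpha\}\times S\qquad(S\subseteq\omega,\ \alpha\in E). \tag{5}$$
In particular, for each $\alpha\in E$ only finitely many $c_{\alpha,n}$ are empty.

*Step 4: the contradiction.* Choose $f:K\to X$ with $f(\alpha,n)\in c_{\alpha,n}$ whenever $\alpha\in E$ and $c_{\alpha,n}\neq\emptyset$. Take $y$ from Step 2, and choose $\alpha\in E$ such that (1) holds throughout $H_\alpha$.

Let $S=\{n:(\alpha,n)\in F(y)\}$. By (5),
$$y\cap a_\alpha=^*\bigcup_{n\in S}c_{\alpha,n}.$$
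A compact set meets only finitely many $c_{\alpha,n}$. So, for all but finitely many $n$, we have $f(\alpha,n)\in y$ if and only if $n\in S$. This contradicts (1). ∎

*Proof of Theorem B.* First suppose that $X$ is separable and $Y$ is not. There is a strictly positive continuous function on $X$ that vanishes at infinity. Adding it to $g$ does not change $g^*$. By Lemma 3.1(a), every cozero-set of $X^*$ is therefore $C^*$-embedded. The same then holds in $Y^*$.

Only countably many summands of $Y$ have non-isolated points. Otherwise, choosing one such point from each would give a non-separable zero-set of $Y$ equal to its own boundary, contrary to Lemma 3.1(b). Hence $Y$ has a clopen discrete subspace of size $\aleph_1$. Its remainder corresponds to $A^*$ for some closed $A\subseteq X$. This contradicts Proposition 3.2.

Now take a counterexample $h:X^*\to Y^*$ with $\lambda=w(X)<w(Y)$ and $\lambda$ least. Then $\lambda>\omega$, and we may take $I=\lambda$. For $0<\alpha<\lambda$, write $h[X_{[0,\alpha)}^*]=N_\alpha^*$ with $N_\alpha$ closed in $Y$. By minimality, $w(N_\alpha)\le\lambda$. Thus some non-separable clopen $Y'\subseteq Y$ misses every $N_\alpha$.

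Write $h^{-1}[Y'^*]=A^*$ with $A$ closed in $X$. Each $A\cap X_{[0,\alpha)}$ is compact. So $\{i:A\cap X_i\ne\emptyset\}$ has finite intersection with every $\alpha<\lambda$, and is therefore countable. Then $A$ is separable and $A^*$ is homeomorphic to $Y'^*$, contradicting the first case. ∎

## 4. Proof of Theorem C

Let $\mathcal L(X)$ be the family of zero-sets of $\beta X$ that miss $X$, including $\emptyset$, ordered by inclusion. Its members are the sets $\{g^*=0\}$ with $g\in C_b(X)$ strictly positive. We use the following published result.

> **Theorem** ([8] and [10, Theorem 2.2]). The poset $\mathcal E(X)$ is anti-isomorphic to $\mathcal L(X)\setminus\{\emptyset\}$.

Theorem C thus follows from this more precise statement.

**Theorem 4.1.**

*(i) Every homeomorphism $X^*\to Y^*$ carries $\mathcal L(X)$ onto $\mathcal L(Y)$.*

*(ii) Every order isomorphism $\mathcal L(X)\to\mathcal L(Y)$ is induced by a homeomorphism $X^*\to Y^*$.*

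### Proof of (i)

Call a clopen subset of $X^*$ *small* if it is $A^*$ for a separable closed $A\subseteq X$. By Theorem B, homeomorphisms of remainders preserve smallness. So it suffices to prove the following characterization.

**Lemma 4.2.** *A zero-set $Z$ of $X^*$ belongs to $\mathcal L(X)$ if and only if $X^*\setminus Z$ is $C^*$-embedded in $X^*$ and every clopen subset of $X^*$ contained in $Z$ is small.*

*Proof.* Suppose $Z=\{g^*=0\}$ with $g$ strictly positive. Lemma 3.1(a) gives the first condition. If $A$ is closed and $A^*\subseteq Z$, then $g|A$ is positive and vanishes at infinity. Hence $A$ is $\sigma$-compact. This gives the second condition.

Conversely, assume both conditions, and write $Z=\{g^*=0\}$ with $g\ge0$. By Lemma 3.1(b), the boundary of $g^{-1}\{0\}$ lies in $X_J$ for some countable $J$. Then $A=g^{-1}\{0\}\setminus X_J$ is clopen and $A^*\subseteq Z$. Since $A^*$ is small, it lies in $X_{J'}^*$ for some countable $J'$. Thus $A\setminus X_{J'}$ is compact.

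It follows that $g^{-1}\{0\}\subseteq X_{J''}$ for some countable $J''$. Add to $g$ a non-negative continuous function that vanishes at infinity and is positive on $X_{J''}$. The sum is strictly positive and defines the same $Z$. ∎

### Proof of (ii)

Put
$$S(X)=\bigcup\{X_C^*:C\subseteq I\text{ countable}\},\qquad T(X)=\bigcup\mathcal L(X).$$
For countable $C$ we have $X_C^*\in\mathcal L(X)$, so $S(X)\subseteq T(X)$.

Every non-empty zero-set $\{g^*=0\}$ meets $S(X)$ [10, Lemma 3.9]. Indeed, each set $\{|g|\le1/n\}$ contains a countably infinite closed discrete set. Choose a countable $C$ such that $X_C$ contains all of these, and use the compactness of $X_C^*$. Since points have bases of zero-set neighbourhoods, it follows that
$$Z\cap S(X)\text{ is dense in }Z\text{ for every zero-set }Z\text{ of }X^*. \tag{6}$$

**Lemma 4.3.** *If $\varphi:T(X)\to[0,1]$ has continuous restriction to every member of $\mathcal L(X)$, then $\varphi$ extends to a continuous function on $X^*$.*

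*Proof.* For $J\subseteq I$, put $S_J=S(X)\cap X_J^*$. For $\varepsilon\ge0$, call $J$ *$\varepsilon$-good* if some continuous $g:X\to[0,1]$ satisfies $|g^*-\varphi|\le\varepsilon$ on $S_J$.

The $\varepsilon$-good sets are closed under subsets and finite unions, and countable sets are $0$-good. If $J$ is $\varepsilon$-good for every $\varepsilon>0$, then it is $0$-good: by (6), the witnesses $g^*$ converge uniformly on $X_J^*$ as $\varepsilon\to0$. By (6) again, it suffices to show that $I$ is $0$-good.

Suppose not. Choose a set $J$ of least cardinality $\lambda$ that is not $0$-good, and identify $J$ with $\lambda$. Fix $\varepsilon>0$ such that $J$ is not $\varepsilon$-good. The $\varepsilon$-good subsets of $J$ form a proper ideal $\mathcal G$ containing $[J]^{<\lambda}$.

*Claim. For every partition $J=\bigsqcup_{n<\omega}J_n$, some tail $J_{\ge m}=\bigcup_{n\ge m}J_n$ belongs to $\mathcal G$.*

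The set $Z=\bigcap_m X_{J_{\ge m}}^*$ belongs to $\mathcal L(X)$. This is witnessed by the function equal to $1/(n+1)$ on $X_{J_n}$ and to $1$ outside $X_J$. By Tietze's theorem, choose a continuous $g:X\to[0,1]$ with $g^*=\varphi$ on $Z$.

If the claim fails, there are points $u_m\in S_{J_{\ge m}}$ with $|g^*(u_m)-\varphi(u_m)|>\varepsilon$. They all lie in one $X_C^*$ with $C$ countable, and $\varphi$ is continuous on this compact set. A cluster point $u$ of the sequence lies in $Z$ and satisfies $|g^*(u)-\varphi(u)|\ge\varepsilon$. This contradiction proves the claim.

By the claim, $\mathcal P(J)/\mathcal G$ has no infinite disjoint family of non-zero elements. Take any ultrafilter $\mathcal U$ on $J$ disjoint from $\mathcal G$. It is uniform. It is also countably complete: if no piece of a countable partition belonged to $\mathcal U$, then every tail would, contrary to the claim.

For $\alpha<\lambda$, let $g_\alpha$ witness that $[0,\alpha)$ is $0$-good. Fix a countable $C\subseteq J$. Then $C\subseteq[0,\alpha)$ for $\mathcal U$-almost all $\alpha$. Since $X_C$ is separable, $g_\alpha|X_C$ is determined by countably many binary digits. By countable completeness, it equals one fixed function $g_C$ for $\mathcal U$-almost all $\alpha$. In particular, $g_C^*=\varphi$ on $X_C^*$.

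The functions $g_C$ agree on overlaps. Their union, extended by $0$ outside $X_J$, is continuous and witnesses that $J$ is $0$-good. This is a contradiction. ∎

Now let $\Phi:\mathcal L(X)\to\mathcal L(Y)$ be an order isomorphism. The members of $\mathcal L(X)$ below a given $Z$ are exactly the zero-sets of the compact space $Z$. A compact Hausdorff space is the space of maximal filters of its zero-set lattice [6]. So there is a unique homeomorphism $h_Z:Z\to\Phi(Z)$ with $h_Z[Z']=\Phi(Z')$ for all zero-sets $Z'$ of $Z$.

The family $\mathcal L(X)$ is closed under finite unions. By uniqueness, the maps $h_Z$ therefore combine into a bijection $h_0:T(X)\to T(Y)$.

By Lemma 4.3, $\psi\circ h_0$ extends continuously to $X^*$ for every continuous $\psi:Y^*\to[0,1]$. By (6), $T(X)$ is dense in $X^*$. Embedding $Y^*$ as a closed subset of a cube, we see that $h_0$ extends to a continuous map $h:X^*\to Y^*$.

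In the same way, $h_0^{-1}$ extends to a continuous map $Y^*\to X^*$. Both compositions are the identity on dense sets, so $h$ is a homeomorphism. It satisfies $h[Z]=\Phi(Z)$ for all $Z\in\mathcal L(X)$. This proves Theorem 4.1, and hence Theorem C. ∎
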